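\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\HA}{\mathcal{HA}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\HH}{{\mathbb H}}
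\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Bounded long-resolvent realizations]{Herglotz--Agler functions:
bounded long-resolvent realizations and their continuation through
the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ball and Kaliuzhnyi-Verbovetskyi represented the general
Herglotz--Agler function over the right polyhalfplane as a Schur
complement of a linear operator pencil with a possibly unbounded
constant coefficient. We show that all the coefficients can be taken
bounded. In at most two variables the pencil can also be chosen free
of spurious singularities: its lower right block is invertible at a
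point of the distinguished boundary exactly when the function
continues through that point with skew-adjoint values. In three or
more variables this is impossible, already for a scalar rational
function. We deduce the answers to two open questions. The
Bessmertny\u{\i} class contains all homogeneous positive holomorphic
functions of $d$ variables if and only if $d\le 3$. McCarthy's
Champagne conjecture, that local operator monotonicity on a convex
subset of $\R^d$ implies global monotonicity, holds if and only if
$d\le 2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cU$ be a nonzero separable Hilbert space and $\cL(\cU)$ the
algebra of bounded operators on it. A \emph{Herglotz function} is a
holomorphic $\cL(\cU)$-valued function with positive semidefinite real
part. Over the unit disk $\D$, with boundary $\T$, these functions are
described by the operator form of the Riesz--Herglotz formula.

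\begin{theorem}\label{T:classical}
For $F\colon\D\to\cL(\cU)$ the following conditions are equivalent.
\begin{enumerate}
\item $F$ is a Herglotz function.
\item There are a unitary $U$ on a Hilbert space $\cX$ and bounded
operators $V\colon\cU\to\cX$ and $R=-R^*$ such that
$F(\zeta)=R+V^*(U-\zeta I)^{-1}(U+\zeta I)V$.
\end{enumerate}
If no proper reducing subspace of $U$ contains $\Ran V$, then
$U-\tau I$ is invertible for precisely those $\tau\in\T$ through which
$F$ continues holomorphically with skew-adjoint values on $\T$.
\end{theorem}

In several variables we work over
$\Pi^d=\{w\in\C^d\colon\re w_k>0\text{ for all }k\}$. The
\emph{Herglotz--Agler class} $\HA(\Pi^d,\cL(\cU))$ consists of the
holomorphic functions whose value at every commuting $d$-tuple of
strictly accretive operators has positive semidefinite real part. The
role of the resolvent is now played by the Schur complement, or
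\emph{long resolvent},
\begin{equation}\label{longres}
f_{\bV}(w)=\bV_{11}(w)-\bV_{12}(w)\bV_{22}(w)^{-1}\bV_{21}(w)
\end{equation}
of a linear pencil acting on $\cU\oplus\cX$,
\begin{equation}\label{pencil}
\bV(w)=\bV_0+w_1\bV_1+\cdots+w_d\bV_d,\qquad
\bV_0=-\bV_0^*,\quad \bV_k\ge0\quad(1\le k\le d).
\end{equation}
The next theorem combines Agler's representation \cite{Agler} with the
main result of Ball and Kaliuzhnyi-Verbovetskyi; see
\cite[Remark 3.2 and Theorem 6.3]{BKV}. Cayley transforms are taken
coordinatewise, and $P(\zeta)=\zeta_1P_1+\cdots+\zeta_dP_d$.

\begin{theorem}\label{T:BKV}
For $f\colon\Pi^d\to\cL(\cU)$ the following conditions are equivalent.
\begin{enumerate}
\item $f\in\HA(\Pi^d,\cL(\cU))$.
\item There are positive kernels $K_1,\dots,K_d$ on $\Pi^d$ with
\[
f(z)^*+f(w)=\sum_{k=1}^d(\overline z_k+w_k)K_k(z,w).
\]
\item There are a unitary $U$ on a Hilbert space $\cX$, orthogonal
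projections $P_1,\dots,P_d$ with sum $I_\cX$, and bounded operators
$V\colon\cU\to\cX$ and $R=-R^*$ such that, for $\zeta\in\D^d$,
\begin{equation}\label{Aglerrep}
F(\zeta):=f\Big(\frac{1+\zeta}{1-\zeta}\Big)
=R+V^*(U-P(\zeta))^{-1}(U+P(\zeta))V.
\end{equation}
\item $f=f_{\bV}$ for a pencil \eqref{pencil} in which
$\bV_1,\dots,\bV_d$ are bounded with sum of the form
$\operatorname{diag}(*,I_\cX)$, while $\bV_0$ is a possibly unbounded
skew-adjoint operator whose domain projects onto $\cU$. Here
\eqref{longres} is interpreted as in \cite[Proposition 6.2]{BKV}.
\end{enumerate}
\end{theorem}

Two features of Theorem \ref{T:classical} are lost in condition (4).
The data are no longer bounded, and the boundary singularities of the
pencil are not tied to those of the function. Our aim is to determine
how far these features can be restored.

Call \eqref{pencil} a \emph{bounded Herglotz--Agler pencil} if all its
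coefficients are bounded and $\bV_{22}(w)$ is invertible for every
$w\in\Pi^d$. Let $\rho(\bV)$ be the set of $w\in(i\R)^d$ at which
$\bV_{22}(w)$ is invertible. Let $\rho(f)$ be the set of points of
$(i\R)^d$ near which $f$ has a holomorphic continuation with
skew-adjoint values on $(i\R)^d$. Since $\bV(w)$ is skew-adjoint on
$(i\R)^d$, we always have $\rho(\bV)\subset\rho(f_\bV)$.

\begin{theorem}\label{T:main}
\leavevmode
\begin{enumerate}
\item[(A)] For every $d$, a function belongs to $\HA(\Pi^d,\cL(\cU))$
if and only if it equals $f_\bV$ for a bounded Herglotz--Agler pencil
$\bV$.
\item[(B)] If $d\le2$, every Herglotz function $f$ on $\Pi^d$ equals
$f_\bV$ for a bounded Herglotz--Agler pencil with
$\rho(\bV)=\rho(f)$.
\item[(C)] If $d\ge3$, there is a scalar rational Herglotz--Agler
function $f$ such that $\rho(\bV)\ne\rho(f)$ for every bounded
Herglotz--Agler pencil with $f_\bV=f$.
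\end{enumerate}
\end{theorem}

Part (A) gives, with bounded coefficients, the representation sought
by Ball \cite{Ball}. Bounded pencils were obtained for rational Cayley
inner matrix functions in \cite{BKV2}, while the general
representations of \cite{ATDY,BKV} use unbounded operators. The closest
precedent for (B) is the theorem of Bickel, Pascoe and Tully-Doyle
\cite{BPT}, which builds on \cite{BSV,BK}. It provides a realization
regular on $\T\times I$ for a scalar inner function on the bidisk that
extends continuously, with modulus one, to a whole band $\T\times I$,
$I\subset\T$ open. Such functions are called \emph{quasi-rational}.
Part (B) needs neither innerness nor a band, and allows operator
values.

Our first application concerns homogeneous functions. Put
$\Omega_d=\bigcup_{\lambda\in\T}(\lambda\Pi)^d$. The class $\cP_d(\cU)$
consists of the holomorphic $f\colon\Omega_d\to\cL(\cU)$ that are
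Herglotz on $\Pi^d$ and satisfy $f(\lambda w)=\lambda f(w)$ for
$\lambda\ne0$ and $f(\overline w)=f(w)^*$. The \emph{Bessmertny\u{\i}
class} $\cB_d(\cU)\subset\cP_d(\cU)$ consists of the functions $f_\bV$
given by bounded Herglotz--Agler pencils with $\bV_0=0$. By \cite{KV}
and \cite[Theorem 6.5]{BKV}, it is exactly the set of Herglotz--Agler
functions in $\cP_d(\cU)$. The two classes agree for $d\le2$. Whether
they agree for $d\ge3$ is a question arising from Bessmertny\u{\i}'s
work \cite{Bes}, and it is listed as open in \cite{BKV2}.

\begin{theorem}\label{T:Bes}
$\cB_d(\cU)=\cP_d(\cU)$ if and only if $d\le3$. For $d\ge4$ the
difference contains a scalar rational function with real coefficients
(multiplied by $I_\cU$).
\end{theorem}

Thus the Agler hypothesis in \cite[Theorem 6.5]{BKV} can be dropped in
three variables, but not in four. The preprint \cite{Bes21} announces
equality of the rational classes for all $d$. Our example is
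incompatible with that announcement for $d\ge4$.

Our second application concerns monotonicity. Let $\HH=i\Pi$ be the
upper halfplane. We call $g$ a \emph{Nevanlinna}
(\emph{Nevanlinna--Agler}) function on $\HH^d$ if $-ig(iw)$ is a
Herglotz (Herglotz--Agler) function on $\Pi^d$. A real function $g$ on
an open set $E\subset\R^d$ is \emph{globally matrix monotone} if
$g(S)\le g(T)$ whenever $S$ and $T$ are commuting $d$-tuples of
selfadjoint matrices with joint spectra in $E$ and $S_k\le T_k$ for all
$k$. Agler, McCarthy and Young \cite{AMY} proved that a $C^1$ function
is \emph{locally} operator monotone on $E$, that is, monotone to first
order along paths of commuting tuples, exactly when it is the
restriction to $E$ of a Nevanlinna--Agler function that continues
analytically across $E$. \emph{McCarthy's Champagne conjecture}, as
stated in \cite{BPT}, asserts that every such function is globally
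matrix monotone when $E$ is convex. It was proved for rational
functions of two variables on rectangles in \cite{AMY}, and for
two-variable quasi-rational functions and for perspective functions in
\cite{BPT}.

\begin{theorem}\label{T:MCC}
The Champagne conjecture holds for $d\le2$, even for star-shaped $E$.
For every $d\ge3$ it fails for a rational function on
$E=(0,\infty)^d$.
\end{theorem}

Section \ref{S:prelim} collects facts about Schur complements and
kernel decompositions. Section \ref{S:bidisk} constructs a realization
over the bidisk with no spurious singularities. Section \ref{S:bounded}
converts \eqref{Aglerrep} into a bounded pencil and proves parts (A)
and (B). Sections \ref{S:monotone} and \ref{S:three} contain the
positive halves of Theorems \ref{T:MCC} and \ref{T:Bes}. All the
negative statements come from one explicit function, studied in Section
\ref{S:example}. We write $\R_+=(0,\infty)$ and $\be=(1,\dots,1)$.

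\section{Preliminaries}\label{S:prelim}

\subsection{Operator pencils}
For a pencil $\bV$ with bounded coefficients put
$H_\bV(w)=\col(I,-\bV_{22}(w)^{-1}\bV_{21}(w))$. Then
$\bV(w)H_\bV(w)=\col(f_\bV(w),0)$, and therefore
\begin{equation}\label{basic}
f_\bV(w)=H_\bV(z)^*\bV(w)H_\bV(w)
\end{equation}
whenever $\bV_{22}(z)$ and $\bV_{22}(w)$ are invertible.

By a \emph{selfadjoint pencil} we mean
$\bL(z)=\bL_0+z_1\bL_1+\cdots+z_d\bL_d$ with bounded coefficients
$\bL_0=\bL_0^*$ and $\bL_1,\dots,\bL_d\ge0$. Its Schur complement
$f_\bL$ is defined as in \eqref{longres}. The substitution
\begin{equation}\label{rotate}
g(z)=if(-iz),\qquad \bL(z)=i\bV(-iz)
\end{equation}
turns a bounded Herglotz--Agler pencil for $f$ into a selfadjoint
pencil for $g$. For $x\in\R^d$, the block $\bL_{22}(x)$ is invertible
exactly when $-ix\in\rho(\bV)$.

\subsection{Schur complements}
Let $\bM=[M_{ij}]$ be bounded and selfadjoint on $\cU\oplus\cX$, with
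$M_{22}$ invertible, and write $\bM/M_{22}$ for its Schur complement.
If $\xi\in\cU\oplus\cX$ has $\cU$-component $u$ and $\bM\xi$ has
$\cX$-component $r$, then completing the square gives
\begin{equation}\label{square}
\langle\bM\xi,\xi\rangle
=\langle(\bM/M_{22})u,u\rangle+\langle M_{22}^{-1}r,r\rangle.
\end{equation}

\begin{lemma}\label{L:Schur}
Let $\bN=\bM+\bB^*\bB$ with $\bB=[B_1\ B_2]$ bounded, and put
$J=I+B_2M_{22}^{-1}B_2^*$. Then $N_{22}$ is invertible if and only if
$J$ is. In that case
\[
\bN/N_{22}-\bM/M_{22}=G^*J^{-1}G,\qquad G=B_1-B_2M_{22}^{-1}M_{21}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $N_{22}=M_{22}(I+M_{22}^{-1}B_2^*B_2)$,
because $I+XY$ and $I+YX$ are invertible together. For $u\in\cU$ put
\[
\xi=\col(u,-M_{22}^{-1}M_{21}u),\qquad
\eta=\xi-\col(0,M_{22}^{-1}B_2^*J^{-1}Gu).
\]
Then $\bB\xi=Gu$ and $\bB\eta=J^{-1}Gu$, and both $\bM\xi$ and
$\bN\eta$ have zero $\cX$-component. Hence
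\[
\langle(\bN/N_{22}-\bM/M_{22})u,u\rangle
=\langle\bN\eta,\xi\rangle-\langle\eta,\bM\xi\rangle
=\langle\bB\eta,\bB\xi\rangle=\langle J^{-1}Gu,Gu\rangle.\qedhere
\]
\end{proof}

\subsection{Bessmertny\u{\i} decompositions}
A \emph{Bessmertny\u{\i} decomposition} of
$h\colon\R_+^m\to\cL(\cU)$ is an identity
\begin{equation}\label{Besdec}
h(x)=\sum_{k=1}^m x_kK_k(x',x),\qquad x,x'\in\R_+^m,
\end{equation}
with positive kernels $K_1,\dots,K_m$ on $\R_+^m$. The next result is
a real-variable version of results of Kalyuzhny\u{\i}-Verbovetzki\u{\i}
\cite{KV} (part (1)) and of Knese \cite{Knese} and \cite{BKV2} (part
(2)). We include a proof because our kernels will be given only on
$\R_+^m$.

\begin{proposition}\label{P:Besdec}
\leavevmode
\begin{enumerate}
\item $h$ has a Bessmertny\u{\i} decomposition if and only if it is the
restriction of a function in $\cB_m(\cU)$.
\item Suppose that this is so, that $\cU=\C^n$, and that $ph$ is a
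polynomial for some nonzero real scalar polynomial $p$. Then the pencil
can be chosen with $\dim\cX<\infty$, and with real matrix coefficients
if the values of $h$ are real matrices. If $n=1$, each
$p^2\,\partial h/\partial x_k$ is a sum of squares of real polynomials.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{(1)} If $h=f_\bV$ with $\bV_0=0$, then \eqref{basic} is a
decomposition. Conversely, factor $K_k(x',x)=H_k(x')^*H_k(x)$, put
$H=\col(H_1,\dots,H_m)$, and let $P_k$ be the projection onto the
$k$-th summand. Then \eqref{Besdec} reads $h(x)=H(x')^*P(x)H(x)$. Let
$\cM$ be the closed span of the vectors $(H(x')-H(\be))u$, and $\iota$
its inclusion map. As $h(x)$ does not depend on $x'$, we have
$\iota^*P(x)H(x)=0$. Define
\[
\bV(w)=[H(\be)\ \ \iota]^*\,P(w)\,[H(\be)\ \ \iota]
\quad\text{on }\cU\oplus\cM.
\]
For $w\in\Pi^m$ we have $\re\bV_{22}(w)\ge(\min_k\re w_k)I$, so
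$\bV_{22}(w)$ is invertible. Moreover
$\bV(x)\col(u,(H(x)-H(\be))u)=\col(h(x)u,0)$. Thus $h=f_\bV$ on
$\R_+^m$. We also get $H(x)=H(\be)-\iota\bV_{22}(x)^{-1}\bV_{21}(x)$,
so $H$ is real analytic.

\smallskip
\textbf{(2)} The values of $h$ are selfadjoint, so \eqref{Besdec} gives
\begin{equation}\label{Loewner}
h(x)-h(x')=H(x')^*P(x-x')H(x).
\end{equation}
Put $q=ph$ and $G=pH$, and choose $N$ at least as large as the degrees
of $p$ and $q$. For $x,a\in\R_+^m$ and distinct $s,s'\ge0$,
\[
G(x+s'a)^*P(a)G(x+sa)
=\frac{q(x+sa)p(x+s'a)-p(x+sa)q(x+s'a)}{s-s'}.
\]
The right side is a polynomial of degree less than $N$ in $s$, and by
continuity the identity persists at $s=s'$. So every $N$-th divided
difference $\Delta$ of $s\mapsto G(x+sa)$ satisfies
$\Delta^*P(a)\Delta=0$. Since $P(a)$ is strictly positive, $\Delta=0$.
Thus $G(x+sa)$ is a polynomial in $s$ of degree less than $N$.

Take a basis $a^1,\dots,a^m$ of $\R^m$ lying in $\R_+^m$. By Lagrange
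interpolation in one variable at a time, $G(\be+\sum_js_ja^j)$ is a
polynomial on $[0,\infty)^m$. By analyticity $G$ is a polynomial on
$\R_+^m$. Hence the vectors $H(x)u$ span a finite-dimensional space,
and $\dim\cM<\infty$. If $h$ has real values, replace each $K_k$ by its
entrywise real part, which is again a positive kernel, and carry out
the construction in real Hilbert spaces. Finally, \eqref{Loewner} gives
$\partial h/\partial x_k=H^*P_kH$. For $n=1$ this says that
$p^2\,\partial h/\partial x_k=\|P_kG\|^2$, a sum of squares.
\end{proof}

\section{The Herglotz class over the bidisk}\label{S:bidisk}

Let $F(\zeta)=\sum_{\alpha\in\Z_+^2}F_\alpha\zeta^\alpha$ be a Herglotz
function on $\D^2$. Define $c\colon\Z^2\to\cL(\cU)$ by $c(0)=\re F_0$,
by $c(\alpha)=c(-\alpha)^*=\frac12F_\alpha$ for
$\alpha\in\Z_+^2\setminus\{0\}$, and by
\begin{equation}\label{RP}
c(m,n)=0\quad\text{if }mn<0.
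\end{equation}
The $c(\alpha)$ are the limits as $r\uparrow1$ of the Fourier
coefficients of the positive functions $\lambda\mapsto\re F(r\lambda)$
on $\T^2$, so $c$ is positive definite on $\Z^2$. By Naimark's dilation
theorem \cite[Chapter 4]{Paulsen} there are commuting unitaries
$W_1,W_2$ on a Hilbert space $\cK$ and a bounded
$V\colon\cU\to\cK$ such that
\[
c(m,n)=V^*W_1^mW_2^nV,\qquad
\cK=\overline{\operatorname{span}}\,\{W_1^mW_2^nVu\colon
m,n\in\Z,\ u\in\cU\}.
\]
Let $\mathsf E$ be the spectral measure on $\T^2$ with
$W_j=\int\overline\lambda_j\,d\mathsf E(\lambda)$, and put
$\mu=V^*\mathsf E(\cdot)V$. This is the representing measure of $F$, as
in \cite{KP}: for each $u$, the measures with densities
$\langle\re F(r\lambda)u,u\rangle$ converge weak-$*$ to
$\langle\mu(\cdot)u,u\rangle$. If $\mu(O)=0$, then $\mathsf E(O)V=0$,
and so $\mathsf E(O)=0$ by the minimality of $\cK$. Hence
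$\supp\mathsf E=\supp\mu$.

\begin{theorem}\label{T:bidisk}
Every Herglotz function $F$ on $\D^2$ has a representation
\eqref{Aglerrep} for which the following conditions on $\tau\in\T^2$
are equivalent.
\begin{enumerate}
\item $U-P(\tau)$ is invertible.
\item $F$ has a holomorphic continuation near $\tau$ with skew-adjoint
values on $\T^2$.
\item $\tau\notin\supp\mu$.
\end{enumerate}
When they hold,
$\|(U-P(\tau))^{-1}\|\le\sqrt2/\operatorname{dist}(\tau,\supp\mu)$.
\end{theorem}

\begin{proof}
\textbf{Construction of the realization.} Put
\[
\cN=\overline{\operatorname{span}}\,\{W_1^{-m}W_2^nVu\colon
m,n\ge0,\ u\in\cU\},\qquad \Sigma=W_1^{-1}W_2,\qquad
\cX=\cN\ominus\Sigma\cN.
\]
The space $\cN$ is invariant under $W_1^{-1}$ and $W_2$, and the
spaces $\Sigma^j\cX$, $j\ge0$, are mutually orthogonal. By \eqref{RP},
$\Ran V\perp\Sigma\cN$, so $\Ran V\subset\cX$. We have
$\cX=\cX_1\oplus\cX_2$, where
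\[
\cX_1=W_1^{-1}\cN\ominus\Sigma\cN,\qquad
\cX_2=\cN\ominus W_1^{-1}\cN.
\]
Let $P_j$ be the projection of $\cX$ onto $\cX_j$. The spaces
$W_1\cX_1=\cN\ominus W_2\cN$ and $W_2\cX_2=W_2\cN\ominus\Sigma\cN$ also
decompose $\cX$ orthogonally. Hence $W=W_1P_1+W_2P_2$ is unitary on
$\cX$. For $k=k_1+k_2$ with $k_j\in\cX_j$, and any $\zeta\in\C^2$,
\begin{equation}\label{key}
(I-WP(\zeta))k=(I-\zeta_1W_1)k_1+(I-\zeta_2W_2)k_2.
\end{equation}

For $\zeta\in\D^2$ put
$G(\zeta)=(I-\zeta_1W_1)^{-1}(I-\zeta_2W_2)^{-1}$. By \eqref{key},
\[
G(\zeta)(I-WP(\zeta))k=(I-\zeta_2W_2)^{-1}k_1+(I-\zeta_1W_1)^{-1}k_2.
\]
For $n\ge1$ we have $W_2^nk_1\in\Sigma\cN$. We also have
$W_1^nk_2\perp\cN$, because $W_1^{-n}\cN\subset W_1^{-1}\cN$. So the
projection of the right side onto $\cX$ is $k$. In other words, the
compression of $G(\zeta)$ to $\cX$ is $(I-WP(\zeta))^{-1}$. With
$R=F_0-c(0)$, the definition of $c$ gives
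\[
F(\zeta)=R+V^*(2G(\zeta)-I)V
=R+V^*(I-WP(\zeta))^{-1}(I+WP(\zeta))V.
\]
This is \eqref{Aglerrep} with $U=W^*$.

\smallskip
\textbf{(1)$\Rightarrow$(2):} The last formula continues $F$ near
$\tau$. Its values on $\T^2$ are skew-adjoint because $WP(\zeta)$ is
unitary there.

\smallskip
\textbf{(2)$\Rightarrow$(3):} As $r\uparrow1$, $\re F(r\lambda)$ tends
to $0$ uniformly on a neighborhood of $\tau$ in $\T^2$, so $\mu$
vanishes on that neighborhood.

\smallskip
\textbf{(3)$\Rightarrow$(1):} Put
$\delta=\operatorname{dist}(\tau,\supp\mu)$ and $Z_j=\tau_jW_j$. Since
$\supp\mathsf E=\supp\mu$, the spectral theorem gives
\begin{equation}\label{gap}
\|(I-Z_1)y\|^2+\|(I-Z_2)y\|^2\ge\delta^2\|y\|^2,\qquad y\in\cK.
\end{equation}
The operator $Z=Z_1^{-1}Z_2$ is a unimodular multiple of $\Sigma$.
Take $k\in\cX$ and put $x=(I-WP(\tau))k\in\cX$. By \eqref{key},
\[
(I-Z_1)k=x-Z_1(I-Z)k_2,\qquad (I-Z_2)k=x+Z_1(I-Z)k_1.
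\]
Apply $\sum_{j=0}^{N-1}Z^j$ to both identities. With
$y=\sum_{j=0}^{N-1}Z^jk$ we obtain
\[
(I-Z_1)y=\sum_{j=0}^{N-1}Z^jx-Z_1(I-Z^N)k_2,\qquad
(I-Z_2)y=\sum_{j=0}^{N-1}Z^jx+Z_1(I-Z^N)k_1.
\]
The spaces $Z^j\cX$ are mutually orthogonal, so \eqref{gap} yields
\[
\delta^2N\|k\|^2\le2\big(\sqrt N\,\|x\|+2\|k\|\big)^2.
\]
Letting $N\to\infty$ gives $\|x\|\ge\delta\|k\|/\sqrt2$. The operator
$I-WP(\tau)=W(U-P(\tau))$ is normal and bounded below. It is therefore
invertible, with the stated bound.
\end{proof}

\begin{remark}
The unitary $W$ is the one that appears in the model of Berger, Coburn
and Lebow \cite{BCL} for the commuting isometries $W_1^{-1}|_\cN$ and
$W_2|_\cN$. The idea of obtaining two-variable realizations from
shift-invariant subspaces is that of Ball, Sadosky and Vinnikov
\cite{BSV} and Bickel and Knese \cite{BK}. Working with the
representing measure is what makes the estimate \eqref{gap} available.
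\end{remark}

\section{Bounded long-resolvent representations over the
polyhalfplane}\label{S:bounded}

The unbounded operator in \cite{BKV} is a Cayley transform of $U$, and
its unboundedness comes from the spectrum of $U$ near $1$. On that part
of the spectrum we use the reciprocal Cayley transform instead, at the
cost of a second copy of the spectral subspace. This is the partial
inversion of ports familiar from network theory.

\begin{proposition}\label{P:bounded}
Let $f$ be given by \eqref{Aglerrep}. There are mutually orthogonal
projections $Q_1,\dots,Q_d$ on a Hilbert space $\widehat\cX$ and
bounded operators $A=-A^*$, $C$ and $D=-D^*$, with $\|A\|\le2$, such
that the following hold for $Q(w)=w_1Q_1+\cdots+w_dQ_d$.
\begin{enumerate}
\item For $w$ in the closure of $\Pi^d$ in $\C^d$ and
$\zeta=\frac{w-1}{w+1}$, the operator $Q(w)-A$ is invertible if and
only if $U-P(\zeta)$ is.
\item For $w\in\Pi^d$,
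\begin{equation}\label{descriptor}
f(w)=D+C(Q(w)-A)^{-1}C^*.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E_+$ be the spectral projection of $U$ for
$\{\lambda\in\T\colon\re\lambda\ge0\}$. Put $E_-=I-E_+$ and
$\cX_\pm=\Ran E_\pm$, and let $\iota\colon\cX_+\to\cX$ be the
inclusion. Define
\[
T=(U+I)(U-I)^{-1}\ \text{ on }\cX_-,\qquad
T=(U-I)(U+I)^{-1}\ \text{ on }\cX_+.
\]
Then $T$ is a skew-adjoint contraction on $\cX$. Write $T_+$ for its
restriction to $\cX_+$. On $\widehat\cX=\cX\oplus\cX_+$ set
$Q_k=P_k\oplus0$ and
\[
A=\begin{bmatrix}-TE_-&\iota\\-\iota^*&-T_+\end{bmatrix},\qquad
C=V^*(I-T)\begin{bmatrix}E_-&\iota\end{bmatrix},\qquad D=R+V^*TV.
\]
The operators $A$ and $D$ are skew-adjoint, and $\|A\|\le2$. We shall
use the identities
\begin{equation}\label{Cayleyid}
(P(w)+I)(U\mp P(\zeta))=P(w)(U\mp I)+(U\pm I).
\end{equation}

\textbf{(1)} The operator $\Gamma=(U-I)E_--(U+I)E_+$ is invertible,
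and
\[
\Phi:=E_--TE_+=(U-I)\Gamma^{-1},\qquad
\Psi:=TE_--E_+=(U+I)\Gamma^{-1}.
\]
The map $(k,\ell)\mapsto(\Phi k+\iota\ell,\iota^*k)$ is a bounded
bijection of $\widehat\cX$, with inverse
$(a,q)\mapsto(E_-a+\iota q,\iota^*a+T_+q)$. Multiplication gives
\[
(Q(w)-A)\begin{bmatrix}\Phi&\iota\\\iota^*&0\end{bmatrix}
=\begin{bmatrix}P(w)\Phi+\Psi&P(w)\iota\\0&I\end{bmatrix}.
\]
By \eqref{Cayleyid},
$P(w)\Phi+\Psi=(P(w)+I)(U-P(\zeta))\Gamma^{-1}$. Since $P(w)+I$ is
invertible, (1) follows. In particular $Q(w)-A$ is invertible on
$\Pi^d$.

\smallskip
\textbf{(2)} Fix $w\in\Pi^d$ and $u\in\cU$. Put $x=Vu$ and
$y=(U-P(\zeta))^{-1}(U+P(\zeta))x$, so that $f(w)u=Ru+V^*y$. Put also
\[
a=\tfrac12\big((U+I)x-(U-I)y\big),\qquad
b=\tfrac12\big((U+I)y-(U-I)x\big).
\]
Then $a+b=x+y$, and \eqref{Cayleyid} shows that $b=P(w)a$. On $\cX_-$
solve the definition of $a$ for $y$, using $2(U-I)^{-1}=T-I$. On
$\cX_+$ solve the definition of $b$ for $y$, using $2(U+I)^{-1}=I-T$.
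The result is
\[
y=Tx+(I-T)k,\qquad\text{where }k=E_-a+E_+b.
\]
Since $a+b=x+y$, it follows that $E_-b+E_+a+Tk=(I+T)x$. Therefore
\[
(Q(w)-A)\begin{bmatrix}a\\\iota^*b\end{bmatrix}
=\begin{bmatrix}E_-(b+Ta)\\\iota^*(a+Tb)\end{bmatrix}
=\begin{bmatrix}E_-\\\iota^*\end{bmatrix}(I+T)x=C^*u.
\]
Consequently
\[
Du+C(Q(w)-A)^{-1}C^*u=Ru+V^*\big(Tx+(I-T)k\big)=f(w)u.\qedhere
\]
\end{proof}

We can now prove parts (A) and (B) of Theorem \ref{T:main} in a more
detailed form.

\begin{theorem}\label{T:bounded}
For $f\colon\Pi^d\to\cL(\cU)$ the following conditions are equivalent.
\begin{enumerate}
\item $f\in\HA(\Pi^d,\cL(\cU))$.
\item $f=f_\bV$ for a bounded Herglotz--Agler pencil of the form
\[
\bV(w)=\begin{bmatrix}D&C\\-C^*&w_1Q_1+\cdots+w_dQ_d-A\end{bmatrix},
\]
where the $Q_k$ are mutually orthogonal projections and $\|A\|\le2$.
\item $f=f_\bV$ for some bounded Herglotz--Agler pencil.
\end{enumerate}
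If $d\le2$, every Herglotz function $f$ has a pencil as in {\rm(2)}
with $\rho(\bV)=\rho(f)$.
\end{theorem}

\begin{proof}
\textbf{(1)$\Rightarrow$(2):} Apply Proposition \ref{P:bounded} to the
representation in Theorem \ref{T:BKV}(3).

\smallskip
\textbf{(2)$\Rightarrow$(3):} This is trivial.

\smallskip
\textbf{(3)$\Rightarrow$(1):} Formula \eqref{basic} and
$\bV_0=-\bV_0^*$ give
\[
f(z)^*+f(w)=\sum_{k=1}^d(\overline z_k+w_k)H_\bV(z)^*\bV_kH_\bV(w),
\]
which is condition (2) of Theorem \ref{T:BKV}.

\smallskip
Now let $d=2$, and apply Proposition \ref{P:bounded} to the
representation of Theorem \ref{T:bidisk}. The Cayley transform maps
$(i\R)^2$ onto $(\T\setminus\{1\})^2$ and is biholomorphic near each
point of $(i\R)^2$. Hence $\rho(\bV)=\rho(f)$. For $d=1$, regard $f$ as
a function of two variables independent of $w_2$, and put $w_2=w_1$ in
the resulting pencil.
\end{proof}

\begin{remark}
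The sum $Q_1+\cdots+Q_d$ cannot be required to equal $I$. If all
coefficients are bounded and $\sum_{k\ge1}\bV_{k,22}$ is strictly
positive, then $t\mapsto f_\bV(t\be)$ is meromorphic at infinity, which
excludes $f(w)=\sqrt{w_1}$. So one must give up either this
normalization or boundedness. Theorem \ref{T:BKV}(4) keeps the former,
and Theorem \ref{T:bounded} keeps the latter. In contrast with
\cite[Theorems 5.1 and 5.2]{BKV}, formula \eqref{descriptor} needs no
growth or eigenvalue condition. For example, the construction
represents $f(w)=w$ as the $(2,2)$ entry of
$\left[\begin{smallmatrix}w&-1\\1&0\end{smallmatrix}\right]^{-1}$.
\end{remark}

\section{The Nevanlinna--Agler class and matrix
monotonicity}\label{S:monotone}

Let $S$ be a commuting tuple of bounded selfadjoint operators on $\cK$.
For a continuous $\cL(\cU)$-valued function $g$ on the joint spectrum
$\sigma(S)$, we define $g(S)\in\cL(\cU\otimes\cK)$ by the
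$*$-homomorphism that sends $X\varphi(\cdot)$ to $X\otimes\varphi(S)$.
For boxes, and scalar functions given by a structured resolvent, the
next theorem is due to Agler, McCarthy and Young \cite{AMY}.

\begin{theorem}\label{T:star}
Let $E\subset\R^d$ be open and star-shaped, and let $\bL$ be a
selfadjoint pencil with $\bL_{22}(x)$ invertible for all $x\in E$. Put
$g=f_\bL$. Then $g(S)\le g(T)$ for all commuting $d$-tuples $S,T$ of
bounded selfadjoint operators with joint spectra in $E$ and
$S_k\le T_k$ for all $k$.
\end{theorem}

\begin{proof}
Let $E$ be star-shaped about $a$. For $0\le r\le1$ the commuting tuples
$S^r=a+r(S-a)$ and $T^r=a+r(T-a)$ have joint spectra in $E$. By the
functional calculus, $\bL_{22}(S^r)$ and $\bL_{22}(T^r)$ are
invertible, and $g(S)$, $g(T)$ are the Schur complements of $\bL(S)$,
$\bL(T)$. Write $\sum_{k\ge1}\bL_k\otimes(T_k-S_k)=\bB^*\bB$. Then
$\bL(T^r)=\bL(S^r)+r\bB^*\bB$. By Lemma \ref{L:Schur} the selfadjoint
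operators
\[
J_r=I+rB_2\bL_{22}(S^r)^{-1}B_2^*
\]
are invertible. They depend norm-continuously on $r$, and $J_0=I$.
Hence $J_1$ is positive, and Lemma \ref{L:Schur} gives
$g(T)-g(S)\ge0$.
\end{proof}

\begin{corollary}\label{C:MCC}
Let $d\le2$, and let $g$ be an $\cL(\cU)$-valued Nevanlinna function on
$\HH^d$ that continues holomorphically across an open star-shaped set
$E\subset\R^d$, with selfadjoint values on $E$. Then $g$ satisfies the
conclusion of Theorem \ref{T:star}. In particular, the Champagne
conjecture is true for $d\le2$.
\end{corollary}

\begin{proof}
For $f(w)=-ig(iw)$ we have $-iE\subset\rho(f)$. Theorem \ref{T:bounded}
and \eqref{rotate} supply a pencil to which Theorem \ref{T:star}
applies.
\end{proof}

On the positive orthant, the existence of a regular pencil has an exact
characterization in any number of variables.

\begin{theorem}\label{T:orthant}
Let $g\colon\R_+^d\to\cL(\cU)$ have positive semidefinite values, and
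put $h(x,s)=sg(x/s)$ on $\R_+^{d+1}$. The following conditions are
equivalent.
\begin{enumerate}
\item $g=f_\bL$ for a selfadjoint pencil with $\bL_{22}(x)$ invertible
for all $x\in\R_+^d$.
\item $h$ is the restriction of a function in $\cB_{d+1}(\cU)$.
\end{enumerate}
If $\cU=\C$, they are also equivalent to:
\begin{enumerate}
\item[(3)] $g$ is globally matrix monotone on $\R_+^d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $x_0=1$. By Proposition \ref{P:Besdec} and homogeneity, (2) holds
as soon as there are positive kernels $K_0,\dots,K_d$ on $\R_+^d$ with
\begin{equation}\label{affine}
g(x)=\sum_{k=0}^dx_kK_k(x',x),\qquad x,x'\in\R_+^d.
\end{equation}

\textbf{(1)$\Rightarrow$(2):} By \eqref{basic}, the identity
\eqref{affine} holds with $K_k(x',x)=H_\bL(x')^*\bL_kH_\bL(x)$. Only
the positivity of $K_0$ needs proof. Let $\xi=\sum_jH_\bL(x^j)u_j$ be a
finite sum, put $u=\sum_ju_j$, and fix $t>0$. Put
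$\bB=[B_1\ B_2]=\col(\bL_1^{1/2},\dots,\bL_d^{1/2})$. In
\[
\bL(t\be)\xi=\sum_j\bL(x^j)H_\bL(x^j)u_j
+\sum_j\sum_{k=1}^d(t-x^j_k)\bL_kH_\bL(x^j)u_j,
\]
the first sum has zero $\cX$-component and the second lies in
$\Ran\bB^*$. So the $\cX$-component of $\bL(t\be)\xi$ has the form
$B_2^*y$. By \eqref{square},
\[
\langle\bL(t\be)\xi,\xi\rangle
=\langle g(t\be)u,u\rangle+\langle Yy,y\rangle,\qquad
Y=B_2\bL_{22}(t\be)^{-1}B_2^*.
\]
Since $\bL((t+s)\be)=\bL(t\be)+s\bB^*\bB$, Lemma \ref{L:Schur} shows
that $I+sY$ is invertible for every $s>0$. Hence $Y\ge0$, and
$\langle\bL(t\be)\xi,\xi\rangle\ge0$. Letting $t\to0$ gives
$\langle\bL_0\xi,\xi\rangle\ge0$, as required.

\smallskip
\textbf{(2)$\Rightarrow$(1):} If $h=f_\bV$, take $\bL(x)=\bV(x,1)$.

\smallskip
\textbf{(1)$\Rightarrow$(3):} This is Theorem \ref{T:star}.

\smallskip
\textbf{(3)$\Rightarrow$(2):} Fix $x^1,\dots,x^n\in\R_+^d$. Put
$D_k=\operatorname{diag}(x^1_k,\dots,x^n_k)$ for $0\le k\le d$, and
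$G=\operatorname{diag}(g(x^1),\dots,g(x^n))$. We first show that
\begin{equation}\label{Jensen}
W^*D_kW<D_k\ \ (0\le k\le d)\quad\Longrightarrow\quad W^*GW\le G.
\end{equation}
Put $Y=(I-W^*W)^{1/2}$, and let $\Theta$ be a $2n\times2n$ unitary with
first block column $\col(W,Y)$. For small $\delta>0$ and $1\le k\le d$,
the $(1,1)$ block of $S_k=\Theta^*(D_k\oplus\delta I)\Theta$ is
$W^*D_kW+\delta Y^2<D_k$. So $S_k\le T_k:=D_k\oplus MI$ for large $M$.
The $(1,1)$ block of $g(S)\le g(T)$ reads
$W^*GW+g(\delta\be)Y^2\le G$, which proves \eqref{Jensen}.

Next consider the cone of all $\sum_{k=0}^d\Lambda_kD_k$, with the
$\Lambda_k$ real and positive semidefinite. It is closed, because the
trace of such a sum controls every $\tr\Lambda_k$. We claim that it
contains $\be\be^\top G$, where $\be\in\R^n$. Otherwise, by separation,
there is a real matrix $Z$ with
\[
D_kZ+Z^\top D_k\ge0\quad(0\le k\le d),\qquad \be^\top GZ\be<0.
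\]
Adding a small multiple of $I$ to $Z$ makes all these inequalities
strict. Then \eqref{Jensen} applies to $W=I-tZ$ for small $t>0$, and
letting $t\to0$ gives $GZ+Z^\top G\ge0$. This is a contradiction.

The claim says that \eqref{affine} can be solved with positive kernels
on every finite subset of $\R_+^d$. Any such solution satisfies
$|K_k(x',x)|^2\le g(x)g(x')/(x_kx'_k)$. By Tychonoff's theorem,
\eqref{affine} can be solved on all of $\R_+^d$.
\end{proof}

\begin{remark}
The implication (3)$\Rightarrow$(2) is in substance due to P\'alfia
\cite{Palfia}, who obtains Schur complement representations of globally
monotone functions on $\R_+^d$. The dilation argument for
\eqref{Jensen} is the one used there.
\end{remark}

\section{The Bessmertny\u{\i} class in three variables}\label{S:three}

\begin{theorem}\label{T:three}
For $d\le3$ and $f\colon\Omega_d\to\cL(\cU)$ the following conditions
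are equivalent.
\begin{enumerate}
\item $f\in\cP_d(\cU)$.
\item $f\in\cB_d(\cU)$.
\end{enumerate}
If $f$ is a rational matrix function, the pencil can be taken of finite
size, and with real coefficients if $f$ has real coefficients.
\end{theorem}

\begin{proof}
Only (1)$\Rightarrow$(2) needs proof. For $d=1$ we have $f(w)=wf(1)$
with $f(1)\ge0$. Let $d=2$ or $3$. The function $g(z)=f(z,1)$ is
holomorphic on an open set containing $\HH^{d-1}\cup\R_+^{d-1}$, and it
is positive semidefinite on $\R_+^{d-1}$. For $z\in\HH^{d-1}$ and
$\varepsilon>0$, homogeneity gives
\[
\im f(z,1+i\varepsilon)=\re f(-iz,\varepsilon-i)\ge0.
\]
So $g$ is a Nevanlinna function of at most two variables. By Theorem
\ref{T:bounded} and \eqref{rotate}, it satisfies condition (1) of
Theorem \ref{T:orthant}. Hence $f$ agrees on $\R_+^d$ with a function
in $\cB_d(\cU)$. By analyticity and homogeneity the two agree on
$\Omega_d$. The last assertion is Proposition \ref{P:Besdec}(2).
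\end{proof}

\section{A Nevanlinna--Agler function with no regular
realization}\label{S:example}

In this section the indices $a,b\in\{1,2,3\}$ are taken modulo $3$. For
$(z,s)\in\C^3\times\C$ put
\[
y_a=z_a+z_1+z_2+z_3,\qquad
\sigma=\frac1{y_1}+\frac1{y_2}+\frac1{y_3},\qquad
\pi=\frac{s}{1+s\sigma},
\]
and define
\begin{equation}\label{h}
h(z,s)=2\sum_ay_a-\sum_a\frac{y_{a-1}^2}{y_a}
+\pi\Big(\sum_a\frac{y_{a-1}^2}{y_a^2}-\frac12\Big).
\end{equation}
The matrix $X=\operatorname{diag}(y_1,y_2,y_3)+s\be\be^\top$ has
determinant $p=y_1y_2y_3(1+s\sigma)$, and its inverse has entries
\[
(X^{-1})_{aa}=\frac1{y_a}-\frac\pi{y_a^2},\qquad
(X^{-1})_{ab}=-\frac\pi{y_ay_b}\quad(a\ne b).
\]
Hence
\begin{equation}\label{h2}
h=2\sum_ay_a-\sum_ay_{a-1}^2(X^{-1})_{aa}-\frac\pi2,\qquad
\pi=\frac{s\,y_1y_2y_3}{p},
\end{equation}
and $ph$ is a polynomial. The matrix $X$ is invertible when
$z\in\HH^3$ and $\im s\ge0$, since then $\im X>0$. By homogeneity it is
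also invertible on $\Omega_4$.

\begin{theorem}\label{T:example}
The function \eqref{h} has the following properties.
\begin{enumerate}
\item For every real $s$, $h(\cdot,s)$ is a Nevanlinna--Agler function
on $\HH^3$.
\item $h\in\cP_4(\C)$.
\item $h\notin\cB_4(\C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{(1)} Fix $s\in\R$ and $z,z'\in\HH^3$. A prime will denote
evaluation at $z'$. Put $\delta_a=y_a-\overline{y'_a}$. Since $s$ is
real, $X-X'^*=\operatorname{diag}(\delta_1,\delta_2,\delta_3)$. Let
$v_a=y_{a-1}X^{-1}e_a$, where $e_a$ is the standard basis vector, and
denote its entries by $v_{a,b}$. Then
\[
\sum_b\delta_b\overline{v'_{a,b}}\,v_{a,b}=v_a'^*(X-X'^*)v_a
=y_{a-1}\overline{v'_{a,a}}-\overline{y'_{a-1}}\,v_{a,a}.
\]
So the function $\varphi_a=y_{a-1}^2(X^{-1})_{aa}=y_{a-1}v_{a,a}$
satisfies
\[
-\varphi_a+\overline{\varphi'_a}
=\sum_b\delta_b\overline{v'_{a,b}}\,v_{a,b}
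-\delta_{a-1}\big(v_{a,a}+\overline{v'_{a,a}}\big).
\]
Moreover $v_{a,a-1}=-\pi/y_a$, and therefore
\[
\pi-\overline{\pi'}
=\pi\overline{\pi'}\,(\overline{\sigma'}-\sigma)
=\sum_a\delta_a\overline{v'_{a,a-1}}\,v_{a,a-1}.
\]
Substituting in \eqref{h2} gives
$h(z,s)-\overline{h(z',s)}=K_\delta(z',z)$, where for $c\in\C^3$
\begin{multline*}
K_c(z',z)=\sum_a\Big[2c_a+c_a\overline{v'_{a,a}}\,v_{a,a}
-c_{a-1}\big(v_{a,a}+\overline{v'_{a,a}}\big)\\
+c_{a+1}\overline{v'_{a,a+1}}\,v_{a,a+1}
+\big(c_{a-1}-\tfrac12c_a\big)\overline{v'_{a,a-1}}\,v_{a,a-1}\Big].
\end{multline*}
This expression is linear in $c$, and
$\delta=\sum_j(z_j-\overline{z'_j})(\be+e_j)$. Thus
\[
h(z,s)-\overline{h(z',s)}
=\sum_{j=1}^3(z_j-\overline{z'_j})K_{\be+e_j}(z',z).
\]
By Theorem \ref{T:BKV} and \eqref{rotate}, it remains to show that
$K_c$ is a positive kernel when $c$ is a permutation of $(2,1,1)$. For
such $c$ we have $c_{a-1}-\frac12c_a\ge0$, so the last two terms in the
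bracket are positive kernels. The first three terms, summed over $a$,
equal
\[
2\sum_ac_a-\sum_a\frac{c_{a-1}^2}{c_a}
+\sum_ac_a\overline{\Big(v'_{a,a}-\frac{c_{a-1}}{c_a}\Big)}
\Big(v_{a,a}-\frac{c_{a-1}}{c_a}\Big).
\]
The constant term is $8-\frac{11}2>0$, so this too is a positive
kernel.

\smallskip
\textbf{(2)} The function $h$ is holomorphic on $\Omega_4$, is
homogeneous of degree one, and has real coefficients. Fix $z\in\HH^3$.
Then $\im\sigma<0$, so the pole $s=-1/\sigma$ of $\pi$ lies in the open
lower halfplane. Hence $h(z,\cdot)$ is bounded and holomorphic on the
closed upper halfplane. By (1) its imaginary part is nonnegative on
$\R$, and so also on $\HH$. It follows that
$\re h(w)=\im h(iw)\ge0$ for $w\in\Pi^4$.

\smallskip
\textbf{(3)} Since $\partial\pi/\partial s=(y_1y_2y_3/p)^2$, formula
\eqref{h} gives
\begin{equation}\label{ChoiLam}
p^2\,\frac{\partial h}{\partial s}
=y_1^4y_3^2+y_2^4y_1^2+y_3^4y_2^2-\tfrac12y_1^2y_2^2y_3^2.
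\end{equation}
Suppose that $h\in\cB_4(\C)$. By Proposition \ref{P:Besdec}(2),
\eqref{ChoiLam} is a sum of squares of real polynomials in $(z,s)$. Put
$s=0$. The map $z\mapsto y$ is linear and invertible, so
\eqref{ChoiLam} equals $\sum_jq_j(y)^2$ for real polynomials $q_j$. The
exponents of each $q_j$ lie in one half of the Newton polytope of the
sum \cite{Reznick}. The lattice points of that half are $(2,0,1)$,
$(1,2,0)$, $(0,1,2)$ and $(1,1,1)$. The only way to write $(2,2,2)$ as
a sum of two of them is $(1,1,1)+(1,1,1)$. So the coefficient of
$y_1^2y_2^2y_3^2$ in $\sum_jq_j^2$ is nonnegative, contradicting
\eqref{ChoiLam}.
\end{proof}

The following corollary completes the proofs of Theorems \ref{T:main},
\ref{T:Bes} and \ref{T:MCC}.

\begin{corollary}\label{C:negative}
Let $d\ge3$, and put $g(z)=h(z_1,z_2,z_3,1)$ and $f(w)=-ig(iw)$, viewed
as functions of $d$ variables.
\begin{enumerate}
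\item $f$ is a Herglotz--Agler function and $-i\R_+^d\subset\rho(f)$,
but no bounded Herglotz--Agler pencil for $f$ satisfies
$-i\R_+^d\subset\rho(\bV)$.
\item $g$ is a Nevanlinna--Agler function that continues analytically
across $\R_+^d$ with real values, but it is not globally matrix
monotone there.
\item $hI_\cU$, viewed as a function of $d+1$ variables, lies in
$\cP_{d+1}(\cU)\setminus\cB_{d+1}(\cU)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The class memberships and the continuation follow from Theorem
\ref{T:example}(1) and (2), which also show that $g\ge0$ on $\R_+^d$. A
Bessmertny\u{\i} decomposition of $hI_\cU$ in $d+1$ variables would
give one of $h$ in four variables: compress to a unit vector and set
the unused variables equal to $z_1$. By Theorem \ref{T:example}(3) this
is impossible, which proves (3). The homogenization of $g$ is $h$, so
$g$ fails condition (2) of Theorem \ref{T:orthant}. It therefore fails
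conditions (1) and (3) of that theorem as well. In view of
\eqref{rotate}, this proves assertions (1) and (2).
\end{proof}

\begin{remark}
The form \eqref{ChoiLam} is a variant of the sextic of Choi and Lam
\cite{CL}. Wronskians that are not sums of squares were used by Kummer,
Plaumann and Vinzant \cite{KPV} as obstructions to definite
determinantal representations. Their computation for the V\'amos
polynomial, combined with Proposition \ref{P:Besdec}, already separates
$\cB_8(\C)$ from $\cP_8(\C)$. The example \eqref{h} has the least
possible number of variables, and, what matters for Corollary
\ref{C:negative}(1) and (2), its dehomogenization remains in the Agler
class.
\end{remark}

\begin{remark}
The map $x\mapsto(x-a)/(b-x)$ is an automorphism of $\HH$ and an order
isomorphism between the selfadjoint matrices with spectrum in $(a,b)$
and those with spectrum in $\R_+$. Composing $g$ with such maps shows
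that, for $d\ge3$, the Champagne conjecture fails on every bounded open
box. The tuples violating monotonicity come from a separation argument,
and we have not determined their least size. For $d=2$, Theorem
\ref{T:bounded} gives a regular pencil on every open set across which
the function continues with selfadjoint values. We have deduced
monotonicity only on star-shaped sets, and leave open the case of a
general connected open subset of $\R^2$.
\end{remark}

\end{document}
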